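\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\bR}{\mathbb{R}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bE}{\mathbb{E}}
\newcommand{\bF}{\mathbb{F}}
\newcommand{\bW}{\mathbb{W}}
\newcommand{\mfg}{\mathfrak{g}}
\newcommand{\mfp}{\mathfrak{p}}
\newcommand{\mfk}{\mathfrak{k}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\pa}{\partial}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\tr}{tr}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}

\begin{document}

\title[Lifting and counting conformal invariants]{Lifting and counting the scalar invariants of conformal geometries}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider conformal Riemannian geometries in all dimensions $n\ge3$. We prove that every M\"obius invariant scalar polynomial in the jets of the linearized curvature is the leading term of a conformal invariant, also beyond the obstruction to the ambient metric in even dimensions. We obtain closed formulae for the number of scalar conformal invariants of each weight, and for the number of global conformal invariants. The same method provides curved analogues of nonlinear invariant operators on densities, with no bound on the order.
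\end{abstract}

\maketitle

\section{Introduction}

The scalar invariants of a Riemannian metric are described by Weyl's classical invariant theory. Fefferman \cite{F} initiated the analogous programme for parabolic geometries, and its conformal version asks for all scalar conformal invariants. In odd dimensions $n$, they all come from the ambient metric of Fefferman and Graham \cite{FG}, by the work of Bailey, Eastwood and Graham \cite{BEG}. In even dimensions the ambient metric is obstructed, and this description stops at the weight $-n$.

Two approaches reach further. Gover's tractor calculus \cite{Go} produces most of the invariants in every dimension. Graham and Hirachi \cite{GrH} announced that, up to finitely many exceptions, the invariants are those contractions of the curvature of an inhomogeneous ambient metric which do not depend on an arbitrary ambiguity tensor. This does not tell us which contractions have that property.

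Thus two basic questions remain. Which leading terms do the invariants have in even dimensions? And how many invariants of a given weight are there, in any dimension? For the weight $-n$, the second question asks for the number of type B Weyl anomalies, cf.\ \cite{Bo}. The answers $1$, $3$ and $12$ for the even invariants in dimensions $4$, $6$ and $8$ were found case by case, the last one by Boulanger and Erdmenger \cite{BE}. Joung, Kim and Kim \cite{JKK} counted the unknowns and the equations of the relevant linear system by characters, but its rank had to be computed separately.

We answer both questions for all dimensions and weights. Every conceivable leading term occurs (Theorem \ref{lift}), and the number of invariants is a coefficient of an explicit integral over $O(n)$ (Theorem \ref{count}). For $n\ge8$, some invariants of weight $-n$ are divergences \cite{CKLTY}. We describe all the even ones, and so we also count the global conformal invariants (Theorem \ref{global}).

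Finally, we treat nonlinear operators on densities (Theorem \ref{dens}). Their flat theory was studied in \cite{EG,OR}, and Ovsienko and Redou asked for curved versions of the bilinear ones. In even dimensions, the ambient constructions in \cite{Al1,CLY} need a bound on the order. Our result has no such bound.

A related lifting problem appears in the work of Slov\'ak and Sou\v cek \cite{SS} on the Grassmannian $Gr(3,3)$. Following \cite{ES}, they ask whether a singular vector in a Verma module lifts to the semi-holonomic Verma module. They produce lifts by translation. They exclude a lift by a \emph{certificate}, a linear form $\ell$ with $\ell\circ\pa=s$, where $\pa$ is the action of $\mfg_1$ on one $\mfg_0$-type and $s$ is the holonomic symbol. Theorem \ref{dens}(i) treats their lifting question for multilinear operators. A certificate always defines a nonzero Koszul homology class, and the tensor identity behind the translation principle, applied to infinite dimensional modules, shows that our nonlinear problems have no such classes. The higher homology vanishes too, so the number of solutions is an Euler characteristic.

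This way of counting goes back to Cayley and Sylvester. For unitary free fields it was developed by Henning, Lu, Melia and Murayama \cite{HLMM}. Our curvature module is not unitary, and in even dimensions not even self-dual, which is the main difficulty. Our homology computations are close in spirit to the descent arguments for linear gauge theories in \cite{BBH,Bo}. For representation theory we refer to \cite{Hu}.

\section{Basic concepts and notation}

Throughout, $n\ge3$ and all coefficients are complex. Let
$\mfg=\mfg_{-1}\oplus\mfg_0\oplus\mfg_1=\mathfrak{so}(n+2,\bC)$
be the algebra of conformal vector fields on the Euclidean space $(\bR^n,\eta)$. Let $P$ be the group of all M\"obius transformations fixing the origin. We write
$$S=S(\mfg_{-1})=\bC[p_1,\dots,p_n],\qquad q=p_1^2+\dots+p_n^2 .$$
The exterior and the trace-free symmetric powers of $\bC^n$ are denoted by $\Lambda^i$ and $S^i_0$.

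Our modules $X=\bigoplus X_m$ are graded by the action of the dilations. The number $m$ is called the \emph{level}, and it runs through a set $c+\{0,1,2,\dots\}$. Each $X_m$ is a finite dimensional $O(n)$-module, $\mfg_1$ lowers the level by one, and $\mfg_{-1}$ raises it by one. A $\mfg$-module always means a $(\mfg,P)$-module of this kind. Tensor products are over $\bC$, with the Leibniz action, unless indicated otherwise.

A \emph{type} is a pair $(\bF,m)$ of an irreducible $O(n)$-module and a level. Vectors of the types $(1,m)$ and $(\det,m)$ are the \emph{even} and \emph{odd scalars}. A vector killed by $\mfg_1$ is \emph{singular}.

The Verma module $V(\bE)=\mathfrak U(\mfg)\otimes_{\mathfrak U(\mfp)}\bE^*=S\otimes\bE^*$ is the dual of the infinite jets of the homogeneous bundle induced by $\bE$. For densities of weight $w\in\bR$ we denote it by $V[w]$. Its generator has the level $-w$.

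We write $H_i(X)=\Tor_i^S(X,\bC)$ for the homology of the Koszul complex $(\Lambda^\bullet\mfg_{-1}\otimes X,\delta)$, and $H^i(X)$ for the cohomology of $(\Lambda^\bullet\mfg_1^*\otimes X,\pa)$. Both $\mfg_{-1}$ and $\mfg_1^*$ have the type $(\bC^n,1)$, and both differentials preserve types. The space $H^0(X)$ consists of the singular vectors, while $H_n(X)=0$ means that no nonzero vector is killed by $\mfg_{-1}$.

The contragredient $X^\vee$ of a $\mfg$-module is its graded dual, with the roles of $\mfg_1$ and $\mfg_{-1}$ exchanged. This functor is exact, it commutes with tensor products, and it fixes the semisimple modules. Dualizing the Koszul complex gives an isomorphism of graded $O(n)$-modules
\begin{equation}\label{dual}
H^i(X)\simeq H_i(X^\vee).
\end{equation}

The group $\bC^*\times SO(n,\bC)$ has three orbits in $\operatorname{Spec}S$: the origin, the rest of the cone $q=0$, and the complement of the cone. If a $\mfg$-module is finitely generated over $S$, then its associated primes and its non-free locus are invariant under this group. Hence its associated primes are among $0$, $(q)$ and $(p_1,\dots,p_n)$, and it is locally free where $q\ne0$. If it is also torsion-free, then it is locally free in codimension one, and so everywhere outside the origin.

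A \emph{conformal invariant of type $(\bF,m)$} is an $O(n)$-equivariant $\bF$-valued polynomial in the components of the curvature and its covariant derivatives in an orthonormal frame, which is multiplied by $e^{-m\Upsilon}$ when $g$ is replaced by $e^{2\Upsilon}g$ and the frame is rescaled. For $\bF=1$ and $\bF=\det$, these are the even and odd scalar conformal invariants of weight $-m$.

\section{Verma modules and the linearized curvature}

\subsection{The regular patterns}
We recall the known facts which we need. Each finite dimensional irreducible $\mfg$-module $\bW$ has a resolution \cite{Le}
$$0\to M_n(\bW)\to\dots\to M_1(\bW)\to M_0(\bW)\to\bW\to0,$$
where $M_i(\bW)$ is the Verma module generated by $H_i(\bW)$. By Kostant's theorem \cite{Ko}, the $\mfg_0$-module $H_i(\bW)$ is irreducible, except that it has two summands for $i=n/2$. It contains no scalars if $0<i<n$. No other irreducible $\mfg_0$-module generates a Verma module with the infinitesimal character of $\bW$.

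Apart from endomorphisms and the components of the differentials, the only nonzero homomorphisms in the pattern are the maps $M_{n-i}\to M_i$, for $n$ even and $0\le i<n/2$. They are unique up to scale \cite{BC,ES}. The translation principle provides an exact equivalence between the categories for any two such characters, and it matches the modules $M_i$.

The case $\bW=\bC$ is dual to the de Rham complex, and $H_i(\bC)$ has the type $(\Lambda^i,i)$. We put
$$Z_1=\ker(M_0(\bC)\to\bC),\qquad Z_2=\ker(M_1(\bC)\to M_0(\bC)).$$
So $Z_2$ consists of the polynomial maps $a:\bC^n\to\bC^n$ with $a(p)\cdot p=0$.

For $\bW=\mfg$, the modules $M_0=S\otimes\bC^n$, $M_1=S\otimes S^2_0$ and $M_{n-1}$ are generated in the levels $-1$, $0$ and $n$. The map $M_1\to M_0$ is dual to the conformal Killing operator $\mathsf K$. We define the \emph{curvature module} $C$ by the exact sequence
\begin{equation}\label{defC}
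0\to C\to M_1(\mfg)\to M_0(\mfg)\to\mfg\to0 .
\end{equation}
Its elements are the linear forms on the jets of a trace-free perturbation $h$ of $\eta$ which vanish on the image of $\mathsf K$. Equivalently, they are the polynomial maps $a:\bC^n\to S^2_0$ with $a(p)p=0$. The module $C$ is generated by the linearized Weyl tensor in level two (the Cotton tensor in level three if $n=3$). By \eqref{defC}, its character $c(t,\gamma)=\sum_jt^j\tr(\gamma|C_j)$, $\gamma\in O(n)$, is
\begin{equation}\label{char}
c(t,\gamma)=\frac{\tr(\gamma|S^2_0)-t^{-1}\tr\gamma}{\det(1-t\gamma)}+(t+t^{-1})\tr\gamma+1+\tr(\gamma|\Lambda^2).
\end{equation}

\begin{lemma}\label{types}
The module $C$ contains no copy of any $\Lambda^i$. If $2d<n$, then $C^{\otimes d}$ and $\mfg^{\otimes d}$ contain no odd scalars.
\end{lemma}

\begin{proof}
If $\bF\subset C_j$ is irreducible, then the evaluation at a real unit vector $p$ is a nonzero $O(n-1)$-map $\bF\to S^2_0(p^\perp)$. There is no such map for $\bF=\Lambda^i$. Next, both tensor powers embed into sums of spaces of polynomials in $2d$ vector variables. Any $2d<n$ real vectors are fixed by a reflection, so an odd scalar polynomial vanishes.
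\end{proof}

\subsection{Admissible modules}
We call a submodule $X$ of a Verma module \emph{admissible} if there is an exact sequence of $\mfg$-modules
\begin{equation}\label{adm}
0\to B\to X\to L\to0,
\end{equation}
where $B$ and $L$ are direct sums of infinite dimensional simple modules, and $B$ is zero or has projective dimension at most one over $S$. Dually, we have $0\to L\to X^\vee\to B\to0$. A vector killed by $\mfg_{-1}$ generates a finite dimensional submodule. Therefore $H_n$ vanishes on $B$, $L$, $X$ and $X^\vee$.

\begin{lemma}\label{list}
The modules $Z_1$, $Z_2$, $C$, and $V[w]$ with $w\notin\{0,1,2,\dots\}$ are admissible. For $X=C$, we have $B=0$ if $n$ is odd, and $B\simeq M_{n-1}(\mfg)/M_n(\mfg)$ if $n$ is even.
\end{lemma}

In the last case, $B$ is generated by the linearized obstruction tensor.

\begin{proof}
A module which is generated by its lowest level and has no singular vectors in higher levels is semisimple.

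Consider $Z_j\subset M_{j-1}$, $j=1,2$, in the de Rham pattern. It is generated in level $j$, and it has no finite dimensional quotient. If $n$ is odd, it has no other singular vectors by the classification, and we take $B=0$.

Let $n$ be even, and let $B$ be the image of $M_{n-j+1}\to M_{j-1}$. The classification shows that $B\subset Z_j$. Any singular vector in a subquotient has the $\mfg_0$-type of some $H_i(\bC)$. So $M_n$ is simple. The module $M_{n-1}/M_n$ is simple too, since $M_{n-1}$ has only one scalar in level $n$. As there is no nonzero map $M_n\to M_1$, we get $B\simeq M_n$ for $j=1$ and $B\simeq M_{n-1}/M_n$ for $j=2$.

A singular vector in $Z_j/B$ of level $i\le n-j+1$ comes from a singular vector in $M_{j-1}$, because $B$ vanishes in level $i-1$. Hence $i=j$. The only case left is $j=2$, $i=n$, but $Z_2$ contains no scalars. So $Z_j/B$ is semisimple. Translation takes $Z_2$ to $C$, which settles $C$.

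Finally, put $\nu=n/2$. The types in $V[w]$ are $(S^l_0,2j+l-w)$, $j,l\ge0$, each occurring once. If such a type is singular in a subquotient, then the infinitesimal characters give the equality of unordered pairs
$$\{|\nu+w|,\ \nu-1\}=\{|\nu+w-2j-l|,\ \nu-1+l\}.$$
For $l>0$ this forces $w=l-1$, which is excluded. So $l=0$, and $j=0$ or $j=\nu+w$. Thus $V[w]$ is simple unless $k=\nu+w$ is a positive integer. In that case $q^k$ is singular, and both $B=q^kS\simeq V[w-2k]$ and the quotient are simple and infinite dimensional.
\end{proof}

\section{Translation by infinite dimensional modules}

The translation principle rests on the identity $V(\bE)\otimes\bW^*\simeq V(\bE\otimes\bW)$. Its usual proof does not need $\bW$ to be finite dimensional. It shows that $F\otimes Y$ is a free $S$-module whenever $F$ is free and $Y$ is arbitrary. Tensoring a free resolution of $X$ with $Y$, we get
\begin{equation}\label{tor}
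H_i(X\otimes Y)=\Tor^S_i(X,Y^-),
\end{equation}
where $Y^-$ is $Y$ with the sign of the action of $\mfg_{-1}$ reversed. Tensoring \eqref{defC} with $Y$, we get $H_i(C\otimes Y)\simeq H_{i+2}(\mfg\otimes Y)$ for $i\ge1$, and the exact sequence
\begin{equation}\label{ker}
0\to H_2(\mfg\otimes Y)\to H_0(C\otimes Y)\to H_0(M_1(\mfg)\otimes Y).
\end{equation}
By iteration,
\begin{equation}\label{shift}
H_i(C^{\otimes d})\simeq H_{i+2d}(\mfg^{\otimes d}),\qquad i\ge1.
\end{equation}

In view of \eqref{dual}, we need the homology of the powers of $C^\vee$ instead. The purpose of this section is to compare the two.

\begin{lemma}\label{prod}
{\rm(i)} If $H_n(Y)=0$, then $H_n(Y\otimes Z)=0$ for every $\mfg$-module $Z$.

\noindent{\rm(ii)} Let $r\ge2$, and let $Y_1,\dots,Y_r$ be $\mfg$-modules, finitely generated over $S$, with $H_n(Y_j)=0$. Then $q$ is injective on $Y_1\otimes\dots\otimes Y_r$.
\end{lemma}

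\begin{proof}
(i) If a nonzero vector is killed by $\mfg_{-1}$, then its component with the lowest level in $Z$ is killed by the action on $Y$ alone.

(ii) The associated primes of $Y_j$ are among $0$ and $(q)$. Filter $Y_j$ by the kernels of the powers of $q$. The last quotient is torsion-free over $S$. The others embed into $\ker q$, which is torsion-free over the domain $S/(q)$. So each quotient embeds into a free module over a ring $A_j\in\{S,S/(q)\}$.

The tensor product thus has a finite filtration whose quotients embed into free modules over the domains $A_1\otimes\dots\otimes A_r$. There $q$ acts as $q(p^{(1)}+\dots+p^{(r)})$. This element is nonzero, since a sum of two null vectors need not be null.
\end{proof}

\begin{lemma}\label{lemB}
Let $B$ be as in \eqref{adm}, and suppose $H_n(Y)=0$.

\noindent{\rm(i)} We have $H_i(B\otimes Y)=0$ for $i\ge1$.

\noindent{\rm(ii)} If also $H_{n-1}(Y)=0$ and $q$ is injective on $Y$, then $q$ is injective on $B\otimes_SY^-$.
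\end{lemma}

\begin{proof}
A free resolution of $B$ of length one shows that the higher $\Tor$ groups vanish, and gives
$$0\to\Tor_1^S(B,Y^-)\to(Y^-)^a\to(Y^-)^b\to B\otimes_SY^-\to0 .$$
Since $B$ is locally free outside the origin, the first term is supported at the origin. If it were nonzero, it would contain a nonzero vector killed by $\mfg_{-1}$. This proves (i), by \eqref{tor}.

In (ii), the kernel of $q$ on $B\otimes_SY^-$ is supported at the origin for the same reason. But the remaining short exact sequence and $H_n(Y)=H_{n-1}(Y)=0$ give $H_n(B\otimes_SY^-)=0$. So this kernel is zero.
\end{proof}

\begin{proposition}\label{compare}
Let $X=X_1\otimes\dots\otimes X_r$ be a product of $r\ge2$ admissible modules, and let $L=L_1\otimes\dots\otimes L_r$. Consider the natural maps
$$H_i(X)\to H_i(L)\to H_i(X^\vee).$$
The second one is bijective for $i\ge1$. The first one is bijective for $i\ge2$ and injective for $i=1$. If $r\ge3$, it is also bijective for $i=1$. Both maps commute with permutations of equal factors.
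\end{proposition}

\begin{proof}
The last claim is clear. For the others, we change one factor at a time, and write $Y$ for the product of the remaining factors. By Lemma \ref{prod}(i), $H_n(Y)=0$. Apply Lemma \ref{lemB}(i) to the long exact sequences of
\begin{gather*}
0\to L_j\otimes Y\to X_j^\vee\otimes Y\to B_j\otimes Y\to0,\\
0\to B_j\otimes Y\to X_j\otimes Y\to L_j\otimes Y\to0 .
\end{gather*}
This gives everything except the surjectivity for $i=1$ and $r\ge3$. For that, we need the injectivity of
$$B_j\otimes_SY^-\to X_j\otimes_SY^-,$$
where $Y$ has at least two factors, each of them some $X_l$ or $L_l$.

The kernel is a quotient of $\Tor_1^S(L_j,Y^-)$, so it vanishes after inverting $q$. By Lemmas \ref{lemB}(ii) and \ref{prod}(ii), it is enough to show that $H_{n-1}(Y)=0$. Since $n-1\ge2$, the part already proved allows us to assume $Y=X_l\otimes Y'$. Embed $X_l$ into a Verma module $F$. Then $F\otimes Y'$ is free, and
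$$H_{n-1}(X_l\otimes Y')\simeq H_n\bigl((F/X_l)\otimes Y'\bigr)=0$$
by Lemma \ref{prod}(i), as $H_n(Y')=0$.
\end{proof}

For two factors the surjectivity can fail, as the quadratic conserved currents of the Laplace equation show. It still holds in the case we need.

\begin{proposition}\label{quadr}
The map $H_1(S^2C)\to H_1(S^2C^\vee)$ is bijective on the scalars.
\end{proposition}

\begin{proof}
We may assume that $n$ is even. The kernel $J$ of $S^2C\to S^2L$ is the image of $B\otimes C$. By Proposition \ref{compare}, it is enough to prove that $H_0(J)\to H_0(S^2C)$ is injective on the scalars. Since $H_0(B\otimes C)$ maps onto $H_0(J)$, we have to show that a nonzero scalar $z\in H_0(B\otimes C)=B\otimes_SC^-$ has a nonzero image in $H_0(S^2C)$.

By \eqref{shift}, $H_{n-1}(C)=H_n(C)=0$. So Lemma \ref{lemB}(ii) shows that $z$ stays nonzero over the open set $q\ne0$. The modules $B$ and $C$ have the same rank $\dim S_0^2-n$, and so they agree on this set. Their fibre at $p$ is $T_p=S^2_0(p^\perp)$. Thus $z$ is a nonzero $SO(n)$-invariant section $z(p)\in T_p\otimes T_{-p}$.

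As $n\ge4$, the space $T_p=T_{-p}$ is an irreducible orthogonal module for the stabilizer of $p$. Hence $z(p)$ is a symmetric tensor. Moreover, $z(-p)=z(p)$, because $-1\in SO(n)$. The transposition of $C\otimes C$ acts on sections by $z(p)\mapsto z(-p)^{\mathsf T}$. Therefore the symmetrization of $z$ is nonzero.
\end{proof}

\section{Curved modules and singular vectors}

\subsection{Certificates}
Let $Y=Y^0\supset Y^1\supset\dots$ be a filtration of a $P$-module by submodules which is finite in each level. We put $\operatorname{gr}^dY=Y^d/Y^{d+1}$. The next lemma is the standard cohomological lifting criterion. The linear form $\ell$ in its proof resembles the certificates of \cite{SS}.

\begin{lemma}\label{cert}
Suppose that a type does not occur in $H^1(\operatorname{gr}^eY)$ for any $e>d$. Then every singular vector of this type in $\operatorname{gr}^dY$ lifts to a singular vector of the same type in $Y^d$.
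\end{lemma}

\begin{proof}
We work within the given type, so all spaces are finite dimensional. Suppose that $v$ does not lift. Choose a linear form $s$ on $\operatorname{gr}^dY$ which vanishes on the images of the singular vectors and has $s(v)\ne0$. Viewed on $Y^d$, it vanishes on $\ker\pa$. So there is a certificate $\ell$ with $\ell\circ\pa=s$.

If $y$ is a preimage of $v$, then $\pa y$ is a cocycle with values in $Y^{d+1}$. The form $\ell$ vanishes on $\pa Y^{d+1}$, while $\ell(\pa y)=s(v)\neq0$. Hence our type occurs in $H^1(Y^{d+1})$. By the long exact sequences, it occurs in some $H^1(\operatorname{gr}^eY)$ with $e>d$.
\end{proof}

We apply this to two kinds of curved modules.

\subsection{Jets of conformal structures}
For a nonzero conformal invariant $I$, consider the expansion for trace-free $h$,
\begin{equation}\label{lead}
I(\eta+\varepsilon h)(0)=\varepsilon^d\,v(h)+O(\varepsilon^{d+1}),\qquad v\ne0 .
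\end{equation}
We call $d$ the \emph{degree} and $v$ the \emph{leading term} of $I$. The next statement is a version of the conformal normal form of \cite[Chapter 8]{FG}.

\begin{proposition}\label{jets}
There is a filtered $P$-module $\cA$ with $\operatorname{gr}^d\cA=S^dC$, such that the conformal invariants of type $(\bF,m)$ correspond bijectively to the $O(n)$-maps $\bF^*\to H^0(\cA)_m$. The passage to $\operatorname{gr}\cA$ gives their leading terms.

The same holds for the conformally invariant natural operators on functions $u$ which are homogeneous polynomials of degree $k$ in the jets of $du$, with $S^dC\otimes S^kZ_1$ in place of $S^dC$.
\end{proposition}

\begin{proof}
Let $\cM$ be the space of trace-free formal series $h=O(|x|^2)$, viewed as the conformal structures $[\eta+h]$. Let $\cD$ be the group of formal diffeomorphisms $x+O(|x|^3)$. Both $P$ and $\cD$ act on $\cM$, the action of $P$ is linear, and $P$ normalizes $\cD$.

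Conversely, suppose that a formal diffeomorphism fixing $0$ takes one element of $\cM$ to another. Its linear part is conformal. After removing this part, its quadratic term is killed by $\mathsf K$, and so it lies in $\mfg_1$. Hence the diffeomorphism belongs to $P\cD$.

Let $\cA$ be the algebra of $\cD$-invariant polynomials on $\cM$, filtered by the order of vanishing at $h=0$. If $\xi$ is homogeneous of degree $j+1\ge3$, then $x+\xi$ changes $h$ by $\mathsf K\xi$ and by terms of degree greater than $j$. The operator $\mathsf K$ is injective on such $\xi$. Choose a complement $N_j$ to its image in each degree $j\ge2$, and put $N=\prod N_j$. By induction on $j$, each $h$ is carried into $N$ by a unique $\phi_h\in\cD$, whose coefficients are polynomial in those of $h$.

We get a polynomial retraction $\pi:\cM\to N$, and $\cA=\pi^*\bC[N]$. The differential of $\pi$ at $0$ is the projection along the image of $\mathsf K$. So the lowest order terms of the elements of $\cA$ are exactly the homogeneous polynomials on $\cM/\operatorname{im}\mathsf K$. Thus $\operatorname{gr}^d\cA=S^dC$, and this identification is $P$-equivariant because $P$ acts linearly.

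An invariant $I$ defines the $\cD$-invariant and $P$-equivariant polynomial $f(h)=I(\eta+h)(0)$. Conversely, let $f$ be such a polynomial. In the geodesic normal coordinates given by an orthonormal frame, any metric has the form $g=\Omega^2(\eta+h)$ with $h\in\cM$ and $\Omega(0)=1$. The coefficients of $h$ are universal polynomials in the curvature and its derivatives, and we put $I(g)=f(h)$. The normal coordinates of $e^{2\Upsilon}g$ differ from those of $g$ by an element of $P\cD$ whose linear part is the dilation by $e^{\Upsilon(0)}$. So $I$ is a conformal invariant. The two constructions are mutually inverse.

In normal coordinates, $\eta+\varepsilon h$ is represented by an element of $\cM$ of the form $\varepsilon(h+\mathsf K\xi)+O(\varepsilon^2)$. Hence $v$ in \eqref{lead} is the lowest order term of $f$.

For the last claim, multiply $\cM$ and $N$ by the space of formal functions modulo constants, whose dual is $Z_1$. Since $\phi_0$ is the identity, the same argument applies.
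\end{proof}

\subsection{Semi-holonomic Verma modules}
Recall from \cite{ES} that $\bar V(\bE)$ is defined like $V(\bE)$, except that the elements of $\mfg_{-1}$ are not required to commute. So $\bar V(\bE)=T\otimes\bE^*$, where $T$ is the tensor algebra of $\mfg_{-1}$. The Cartan connection provides invariant operators into the semi-holonomic jets. Hence a $P$-map $\bF^*\to\bar V(\bE_1)\otimes\dots\otimes\bar V(\bE_k)$ defines a $k$-linear invariant operator on all conformal manifolds. As in \cite{SS}, we call such operators \emph{strongly invariant}.

\begin{proposition}\label{semi}
The $P$-module $\bar V(\bE)$ has a filtration with $\operatorname{gr}^d=Z_2^{\otimes d}\otimes V(\bE)$.
\end{proposition}

\begin{proof}
The module $\bar V(\bE)$ is induced to a Lie algebra $\mathfrak f\oplus\mfp$, where $\mathfrak f$ is the free Lie algebra on $\mfg_{-1}$. The kernel of the projection of this algebra to $\mfg$ is $\mfk=[\mathfrak f,\mathfrak f]$. We filter by the submodules $\mfk^d\bar V(\bE)$.

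The Lie algebra $\mfk$ is free by the Shirshov--Witt theorem, and $T=\mathfrak U(\mathfrak f)$ is free over $\mathfrak U(\mfk)$. So multiplication identifies $(\mfk/[\mfk,\mfk])^{\otimes d}\otimes V(\bE)$ with $\operatorname{gr}^d$. Computing the first homology of $\mfk$ from the resolution $0\to T\otimes\mfg_{-1}\to T\to\bC\to0$, we get the classical Magnus isomorphism
$$\mfk/[\mfk,\mfk]\simeq\ker(S\otimes\mfg_{-1}\to S)=Z_2 .$$
It is induced by the $P$-maps $\mfk\to T\otimes\mfg_{-1}\to M_1(\bC)$. Here $T\otimes\mfg_{-1}\subset\bar V[0]$ is the semi-holonomic version of $M_1(\bC)$, and the first map is the action on $1\in\bar V[0]$.
\end{proof}

\subsection{The main results}
By Proposition \ref{jets}, the leading term of a scalar conformal invariant is a singular scalar in $S^dC$. Our first theorem says that there is no other condition.

\begin{theorem}\label{lift}
Every singular scalar in $S^dC$, even or odd, is the leading term of a scalar conformal invariant.
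\end{theorem}

For odd $n$, and up to the level $n$ for even $n$, this is covered by the theory in \cite{BEG,FG}. To state the counting results, we use the character \eqref{char} and put
$$\Phi(s,t,\gamma)=\prod_{j\ge2}\det(1-st^j\gamma|C_j)^{-1}=\exp\sum_{k\ge1}\frac{s^k}{k}\,c(t^k,\gamma^k).$$
The Haar measure on $O(n)$ has total mass one.

\begin{theorem}\label{count}
The space of even scalar conformal invariants of weight $-m$ and degree at least $d$, modulo those of higher degree, has dimension equal to the coefficient of $s^dt^m$ in
$$\int_{O(n)}\det(1-t\gamma)\,\Phi(s,t,\gamma)\,d\gamma .$$
In particular, for $s=1$ this is the Hilbert series of the algebra of even invariants. For the odd invariants, the dimension is zero if $2d<n$. Otherwise it is given by the same formula with $d\gamma$ replaced by $\det\gamma\,d\gamma$.
\end{theorem}

\begin{theorem}\label{global}
Let $n$ be even. An even scalar conformal invariant of weight $-n$ integrates to zero on all closed manifolds if and only if it is the divergence of a conformal invariant of type $(\bC^n,n-1)$. Modulo such divergences, the space of even invariants of weight $-n$ has dimension $\sum_{d=2}^{n/2}b_d$, where $b_d$ is the coefficient of $s^dt^n$ in
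$$\int_{O(n)}\det(1-t\gamma)^2\,\Phi(s,t,\gamma)\,d\gamma .$$
\end{theorem}

Alexakis \cite{Al2} proved that an even Riemannian scalar of weight $-n$ with conformally invariant integral is the sum of a conformal invariant, a divergence, and a multiple of the Pfaffian. Only the last term contributes on the round sphere. So there are exactly $1+\sum b_d$ linearly independent integrals of this kind.

\begin{theorem}\label{dens}
{\rm(i)} Let $k\ge2$ and $w_1,\dots,w_k\notin\{0,1,2,\dots\}$. Every M\"obius invariant $k$-linear differential operator on densities of these weights, with values in an irreducible tensor bundle, is strongly invariant.

\noindent{\rm(ii)} Let $n$ be even. All M\"obius invariant polynomial differential operators from densities of weight $w$ to densities have curved analogues if and only if $w$ is not a positive integer.
\end{theorem}

\section{The proof of Theorems \ref{lift} and \ref{count}}

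Both theorems follow from one vanishing statement.

\begin{lemma}\label{vanish}
Let $i\ge1$ and $d\ge0$. Then $H^i(S^dC)$ contains no even scalars. If $2d\ge n$, it contains no odd scalars either.
\end{lemma}

\begin{proof}
For $d\le1$ we have $2d<n$, and already $\Lambda^i\otimes S^dC$ contains no even scalars, by Lemma \ref{types}.

Let $d\ge2$. By \eqref{dual} and Propositions \ref{compare} and \ref{quadr}, the scalars in $H^i(S^dC)$ are the same as those in $H_i(S^dC)$. By \eqref{shift}, this is a direct summand of $H_{i+2d}(\mfg^{\otimes d})$. By Kostant's theorem, it can contain scalars only if $i+2d=n$. In that case $2d<n$, and $H_n(\mfg^{\otimes d})\subset\det\otimes\mfg^{\otimes d}$ has no even scalars, by Lemma \ref{types}.
\end{proof}

\subsection{The lifts}
Let $v\in S^dC$ be a nonzero singular scalar. If $v$ is odd, then $2d\ge n$ by Lemma \ref{types}. So for both parities, Lemma \ref{vanish} shows that the type of $v$ does not occur in $H^1(S^eC)$ for $e>d$. By Lemma \ref{cert} and Proposition \ref{jets}, $v$ is the leading term of a conformal invariant. This proves Theorem \ref{lift}.\qed

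\subsection{The count}
By Theorem \ref{lift}, the dimension in Theorem \ref{count} is the multiplicity of the type $(\chi,m)$ in $H^0(S^dC)$, where $\chi=1$ or $\chi=\det$. For $\chi=\det$ and $2d<n$, it is zero by Lemma \ref{types}. In all other cases, Lemma \ref{vanish} shows that it equals the Euler characteristic
\begin{equation}\label{euler}
\sum_{i=0}^n(-1)^i\dim\operatorname{Hom}_{O(n)}\bigl(\chi\otimes\Lambda^i,(S^dC)_{m-i}\bigr).
\end{equation}
The graded character of $\bigoplus_dS^dC$ is $\Phi$, and $\sum_i(-t)^i\tr(\gamma|\Lambda^i)=\det(1-t\gamma)$. The orthogonality of characters now gives Theorem \ref{count}.\qed

\section{The proof of Theorem \ref{global}}

Here $n\ge4$ is even. By Lemma \ref{types}, and since $C$ starts in level two, only the degrees $2\le d\le n/2$ occur. Fix such a $d$ and put $X=S^dC$.

\subsection{The linearized problem}
We first locate the homology in the types of the de Rham pattern.

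\begin{lemma}\label{forms}
For $j\ge0$, the type $(\Lambda^i,n-i)$ can occur in $H_{j+2d}(\mfg^{\otimes d})$ only if $i=j+2d=n/2$. For $j\ge1$, the same holds for $H_j(X)$ and $H^j(X)$.
\end{lemma}

\begin{proof}
As a $\mfg_0$-module, this type is $H_{n-i}(\bC)$. So it has the trivial infinitesimal character, and only the $\mfg$-invariants in $\mfg^{\otimes d}$ can contribute. These are $SO(n+2)$-invariant tensors of rank $2d<n+2$, so $O(n)$ acts on them trivially. Their homology in degree $j+2d$ has the type $(\Lambda^{j+2d},j+2d)$. The exterior powers are pairwise non-isomorphic $O(n)$-modules, and the first claim follows.

The claim for $H_j(X)$ follows from \eqref{shift}. Since $B$ starts in level $n$, the map $X\to X^\vee$ is bijective in all levels up to $n$. So \eqref{dual} gives the claim for $H^j(X)$.
\end{proof}

Let $E^{i,j}$ be the space of even scalars of level $n$ in $\Lambda^i\mfg_{-1}\otimes\Lambda^j\mfg_1^*\otimes X$. Identify $\Lambda^i\mfg_{-1}$ with $\Lambda^{n-i}\mfg_{-1}^*\otimes\det$, shifting the level by $n$. Then $\bigoplus E^{i,j}$ becomes the relative cochain complex of the pair $(\mfg,CO(n))$, with values in $X$ twisted by the orientation character. Since $[\mfg_{-1},\mfg_1]\subset\mfg_0$, its differential is the sum of $\pa$ and $\delta$, up to signs.

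So $E$ is a finite dimensional double complex, which we grade by $j-i$. Its Euler characteristic is $b_d$. We write $\mathbb H^\bullet$ for its total cohomology and $U_i$ for the kernel of $\pa$ on $E^{i,0}$. Thus $U_i$ is the multiplicity space of the singular vectors of type $(\Lambda^i,n-i)$.

\begin{lemma}\label{double}
We have $U_0\cap\mfg_{-1}X=\delta U_1$ and $\dim U_0/\delta U_1=b_d$.
\end{lemma}

\begin{proof}
By Lemma \ref{forms}, the $\pa$-cohomology of $E$ consists of the spaces $U_i$ in the degrees $-i$, and possibly one more term in the degree $-2d\le-4$. Hence $\mathbb H^k=0$ for $k>0$, and $\mathbb H^0=U_0/\delta U_1$.

By the same lemma, the $\delta$-homology lies in the terms $E^{0,j}$, and possibly in one more term of degree $2d$. Hence $\mathbb H^k=0$ for $k<0$, and the projection to $E^{0,0}$ embeds $\mathbb H^0$ into $H_0(X)=X/\mfg_{-1}X$. Both claims follow.
\end{proof}

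\subsection{The curved problem}
Let $u\in U_1$. By Lemma \ref{forms}, the type $(\Lambda^1,n-1)$ occurs in no $H^1(S^eC)$ with $d<e\le n/2$. For larger $e$, the module $S^eC$ vanishes in the relevant levels. So Lemma \ref{cert} lifts $u$ to a conformal invariant $T$ of type $(\bC^n,n-1)$. Locally, $T$ corresponds to a conformally invariant $(n-1)$-form. Hence $\operatorname{div}T$ is a conformal invariant of weight $-n$. It has degree at least $d$, and its term of degree $d$ is $\delta u$.

Conversely, let $I$ have vanishing integrals and the leading term $v\in U_0$. Apply \eqref{lead} at all points of a flat torus, with $h$ supported in a chart. We get $\int v(h)\,dx=0$ for all compactly supported $h$. So $v$ is a total derivative as a differential polynomial in $h$. In other words, its class in $H_0(M_1(\mfg)^{\otimes d})$ is zero.

Now replace the factors of $C^{\otimes d}$ by $M_1(\mfg)$ one at a time, and use \eqref{ker}. The kernel in the first step is $H_2(\mfg\otimes C^{\otimes(d-1)})\simeq H_{2d}(\mfg^{\otimes d})$. In the later steps it is zero, as $Y$ has a free factor. By Lemma \ref{forms} with $i=j=0$, the first kernel has no even scalar of level $n$. Hence $v\in\mfg_{-1}X$, and so $v=\delta u$ with $u\in U_1$, by Lemma \ref{double}.

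Subtracting $\operatorname{div}T$ from $I$ raises the degree. After finitely many steps we reach zero, which proves the first claim of Theorem \ref{global}. We have also seen that the terms of degree $d$ of these divergences fill exactly $\delta U_1$. The dimension formula now follows from Theorem \ref{lift} and Lemma \ref{double}.\qed

\section{The proof of Theorem \ref{dens}}

\subsection{Multilinear operators}
The flat operator is a $P$-map from $\bF^*$ to the singular vectors in $V=V[w_1]\otimes\dots\otimes V[w_k]$. By Proposition \ref{semi}, the product of the semi-holonomic modules has a filtration with $\operatorname{gr}^0=V$, where $\operatorname{gr}^d$ is a sum of copies of $Z_2^{\otimes d}\otimes V$.

For $d\ge1$, this is a product of at least three admissible modules, by Lemma \ref{list}. It is free over $S$, since $V[w_1]$ is. So \eqref{dual} and Proposition \ref{compare} give
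$$H^1(Z_2^{\otimes d}\otimes V)\simeq H_1(Z_2^{\otimes d}\otimes V)=0 .$$
Lemma \ref{cert} provides the lift, which proves (i).

\subsection{Polynomial operators}
We use two known results for even $n$. The operator $\Delta^k$ on densities of weight $k-n/2$ has a curved analogue for $k\le n/2$ by \cite{GJMS}, and it has none for $k>n/2$ by \cite{GoH}. The second result shows that the condition in (ii) is necessary.

Let $w$ not be a positive integer. We may treat the homogeneous components of the operator separately. The linear ones are multiples of the identity or of $\Delta^k$ with $k\le n/2$, so they extend. If $w\ne0$, the nonlinear ones extend by polarization and (i).

Let $w=0$. The value of $u$ at the origin is $P$-invariant, and the symmetric algebra of $V[0]$ is $\bC[u]\otimes\bigoplus_kS^kZ_1$ as a $P$-module. So it remains to extend the singular scalars in $S^kZ_1$ for $k\ge2$. Differentiation with respect to $u$ gives an exact sequence of $\mfg$-modules
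$$0\to S^kZ_1\to S^kV[0]\to S^{k-1}V[0]\to0 .$$
The last two terms are direct summands of free modules. Hence $H_1(S^dC\otimes S^kZ_1)=0$. For $d\ge1$, Proposition \ref{compare} and \eqref{dual} then give $H^1(S^dC\otimes S^kZ_1)=0$. We conclude by Lemma \ref{cert} and the second part of Proposition \ref{jets}.\qed

\subsection{Concluding remarks}
In low weights the formulae can be evaluated by hand. For the even invariants with $n=m=8$, the alternating sums are as follows.
$$
\begin{array}{c|l|l}
d&\text{Theorem \ref{count}}&\text{Theorem \ref{global}}\\ \hline
2&7-8+3-2+1=1&7-16+21-20+9=1\\
3&11-7=4&11-14+5=2\\
4&7&7
\end{array}
$$
The pairs $(7,8)$ and $(11,7)$ are the numbers of unknowns and equations found in \cite{JKK}. The totals agree with the twelve invariants of \cite{BE}, and with the ten which remain modulo divergences, see \cite[Section 4.5]{BS} and the references there. Beyond the obstruction, in dimension four, \eqref{euler} gives two even and two odd invariants of weight $-6$, and five even and three odd ones of weight $-8$.

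We do not obtain closed expressions for the invariants themselves. Given a leading term, the corrections are found degree by degree from linear systems, which Lemma \ref{vanish} shows to be always solvable.

Theorem \ref{dens}(i) leaves open which multilinear operators extend when some of the weights are nonnegative integers. It would also be interesting to count the CR invariants in this way. There the algebra $S$ is not commutative, and Proposition \ref{compare} needs a different proof.

\end{document}
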